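\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fix}{\operatorname{Fix}}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}

\title{Orbit equivalence for Cantor minimal actions of polycyclic groups with arbitrary stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every minimal action of a virtually polycyclic group on a Cantor set, free or not, is orbit equivalent to a minimal homeomorphism. Such actions are therefore classified, up to orbit equivalence, by their invariant measures. The proof uses an absorption theorem with no \'etale hypothesis and a continuous embedding of the orbit relation into tail equivalence.
\end{abstract}

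\section{Introduction}

In \cite{Put}, Putnam constructs minimal \'etale equivalence relations whose $C^*$-algebras have prescribed $K$-theory. Each is obtained from an AF-equivalence relation by joining classes along a closed set of measure zero. He also observes \cite[Remark 3.7]{Put} that one equivalence relation may carry two \'etale topologies, only one of which is AF. Behind both facts lies a basic question of Cantor dynamics: which equivalence relations admit an AF topology?

We recall the terminology. Two equivalence relations are \emph{orbit equivalent} if a homeomorphism of the underlying spaces carries one onto the other. A relation is \emph{affable} if it is orbit equivalent to an AF-equivalence relation. For minimal relations on a Cantor set, this is the same as being orbit equivalent to a minimal homeomorphism \cite{GPS1,GPS2}. Giordano, Matui, Putnam and Skau \cite{GMPS} proved that every minimal action of a finitely generated abelian group is affable.

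A minimal action of an abelian group is free modulo its kernel, so its orbit relation is \'etale from the outset. This fails for the simplest non-abelian groups. For example, let $A$ in $SL_2(\Z)$ be hyperbolic and let $\Gamma=\Z^2\rtimes_A\Z$ act by affine maps on $X=\Z_p^2$, where $\Z_p$ denotes the $p$-adic integers. The action is minimal, but the pairs $(x,Ax)$ accumulate on the diagonal. The topology which the orbit relation inherits from $\Gamma\times X$ is not \'etale, and the absorption theorems of \cite{GPS2,Mat1} do not apply to it.

Our main result covers such actions. Recall that a group has \emph{finite Pr\"ufer rank} if there is a bound on the number of generators needed for its finitely generated subgroups.

\begin{thm}\label{main}
Let $\Gamma$ be a countable, virtually solvable group of finite Pr\"ufer rank, acting minimally on a Cantor set. If the stabilizer of every point is virtually polycyclic, then the action is orbit equivalent to a minimal homeomorphism.

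In particular, this holds for every minimal action of a virtually polycyclic group on a Cantor set.
\end{thm}

It follows from \cite{GPS1} that two such actions, of possibly different groups, are orbit equivalent if and only if some homeomorphism matches their invariant probability measures. The example above is orbit equivalent to $x\mapsto x+1$ on $\Z_p$. So is the affine action of $\Z[1/n]\rtimes\Z$ on $\Z_p$, when $p$ does not divide $n$.

Theorem \ref{main} is deduced from two further results. Let $E_0$ denote tail equivalence on $\{0,1\}^{\mathbb N}$. A relation $R$ on $X$ \emph{embeds continuously in $E_0$} if there is a continuous injection $\theta:X\to\{0,1\}^{\mathbb N}$ such that $(x,y)\in R$ exactly when $(\theta(x),\theta(y))\in E_0$.

\begin{thm}\label{embed}
Let $\Gamma$ be as in Theorem \ref{main}, acting on a compact, metrizable, totally disconnected space with virtually polycyclic stabilizers. Then the orbit relation embeds continuously in $E_0$.
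\end{thm}

\begin{thm}\label{criterion}
A minimal, almost finite action of a countable group on a Cantor set is affable if and only if its orbit relation embeds continuously in $E_0$.
\end{thm}

Almost finiteness \cite{Mat2} is recalled in the last section; it does not require freeness. Combining our results with those of \cite{Put}, we obtain \'etale topologies with prescribed $K$-theory on the orbit relations in Theorem \ref{main}. The ordered group $D_m$ is defined in the next section.

\begin{cor}\label{Kcor}
Let $R$ be the orbit relation of an action as in Theorem \ref{main}. Let $G_0$ be a simple, acyclic dimension group with order unit whose quotient by its infinitesimals is $D_m(R)$, and let $G_1$ be a countable, torsion-free abelian group. Then $R$ has an \'etale topology in which $C^*(R)$ is tracially AF and $K_*(C^*(R))\cong(G_0,G_1)$.
\end{cor}

Let us describe the proof and its sources. The first ingredient is an absorption theorem. Matui's theorem \cite{Mat1} (see also \cite{Mel}) allows a minimal AF-equivalence relation to be enlarged along a thin closed set, provided that the set and the new relation are \'etale and the two topologies are compatible. We remove these conditions. The method of splitting, copying and extending is that of \cite{GPS2,Mat1}. The additional observation is that, once the relation on the thin set has been split down to the diagonal, there is no topology left to be matched.

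The second ingredient deals with stabilizers. The points with stabilizer $H$ are governed by a free action of $N(H)/H$, where $N(H)$ is the normalizer. In the Borel setting, this reduces the problem to free actions, as was shown by Schneider and Seward \cite{SS}. It is how Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} pass from free actions to all Borel actions of polycyclic groups in their proof of hyperfiniteness. In our setting, the set of points with a given stabilizer is only a $G_\delta$, and it may be dense with dense complement. These sets therefore cannot be treated separately. We assemble them by a sum theorem, Theorem \ref{sum}.

We rely on \cite{CJMST} for the finite dimensionality of free actions, and the construction in Proposition \ref{free} adapts ideas from there and from \cite{GJ}. For free actions, Theorem \ref{embed} is the topological form of a result of \cite{CJMST}. Continuous embeddings in $E_0$ for $\Z$ and $\Z^d$ go back to \cite{BJ} and \cite{GJ}.

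We do not settle the conjecture of Giordano, Putnam and Skau that all free minimal actions of amenable groups are affable. Glasner and Liu \cite{GL} have shown that these actions are almost finite, so Theorem \ref{criterion} reduces the conjecture to a continuous form of Weiss' question on hyperfiniteness. Their result is not used in our proofs.

The second section collects preliminaries. The third contains the absorption and sum theorems. Theorem \ref{embed} is proved in the fourth section, and the remaining results in the fifth.

\section{Equivalence relations}

By a \emph{space} we mean a compact, metrizable, totally disconnected space. We write $\Delta$ for the diagonal. For an equivalence relation $R$, we let $R[Y]$ be the saturation of $Y$ and put $R|Y=R\cap(Y\times Y)$. The relation generated by $R$ and $Q$ is $R\vee Q$.

We let $M(R)$ be the set of $R$-invariant probability measures. A closed set is \emph{thin} if it is null for all of them. The ordered group $D_m(R)$, with order unit $[1]$, is the quotient of $C(X,\Z)$ by the functions having integral zero for every measure in $M(R)$.

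An AF-equivalence relation $T$ is an \'etale equivalence relation which is an increasing union of compact open subrelations. It can be represented as tail equivalence on a Bratteli diagram \cite[Theorem 3.9]{GPS2}. We then let $T_n$ be the set of pairs of paths which agree after level $n$. If $T$ is minimal, on a Cantor set, we have the following standard facts.
\begin{enumerate}
\item[(F1)] A thin set has clopen neighbourhoods of uniformly small measure. A non-empty clopen set has measure bounded away from zero.
\item[(F2)] If $f$ is continuous and $\int f\,d\mu>0$ for all $\mu$ in $M(T)$, then for all large $n$ the sum of $f$ over every $T_n$-class is positive.
\item[(F3)] A closed set meeting each class at most once is thin.
\end{enumerate}
The first follows from compactness of $M(T)$. The second holds because limits of uniform measures on $T_n$-classes are invariant. The third holds because the sizes of the $T_n$-classes tend to infinity uniformly. The first two also hold for minimal actions of amenable groups, with sums over F\o lner sets in (F2).

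We will quote two theorems.

\begin{thm}[{\cite{GPS1,GPS2}; see \cite[Section 2]{GMPS}}]\label{GPS}
For minimal AF-equivalence relations $T,T'$ on Cantor sets, the following are equivalent: $T$ and $T'$ are orbit equivalent; some homeomorphism carries $M(T)$ onto $M(T')$; $D_m(T)\cong D_m(T')$ as ordered groups with order unit. Moreover, $T$ is orbit equivalent to a minimal homeomorphism.
\end{thm}

\begin{thm}[{a special case of \cite[Lemma 4.15]{GPS2}}]\label{unknot}
Let $T$ be a minimal AF-equivalence relation on a Cantor set $X$. Let $Y$ and $Y'$ be closed sets, each meeting every class at most once. Then every homeomorphism $Y\to Y'$ extends to a homeomorphism of $X$ carrying $T$ onto itself.
\end{thm}

The next definition is that of an AF-equivalence relation with the \'etale condition left out.

\begin{defn}
A \emph{filtration} of an equivalence relation $R$ on a space $X$ is a sequence $\Delta=K_0\subseteq K_1\subseteq\cdots$ of equivalence relations with union $R$, such that each $K_n$ is closed in $X\times X$ and relatively open in $K_{n+1}$. If one exists, we say that $R$ is \emph{continuously hyperfinite}.
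\end{defn}

This property is invariant under orbit equivalence, passes to closed subsets, and holds for AF-equivalence relations. Note that $K_n\setminus\Delta$ is compact.

\begin{lemma}\label{quotient}
Let $K$ be an equivalence relation on a space $X$ such that $K$ and $K\setminus\Delta$ are closed. Then $X/K$ is a space.
\end{lemma}

\begin{proof}
As $K$ is closed, $X/K$ is compact and metrizable. The quotient map is injective on sets of small diameter. So $X/K$ is a finite union of closed zero-dimensional subsets, and hence is zero-dimensional.
\end{proof}

\begin{lemma}\label{copy}
Let $R$ be continuously hyperfinite on a space $X$, and let $T$ be a minimal AF-equivalence relation on a Cantor set. There is a homeomorphism $\theta$ of $X$ onto a $T$-thin set which carries $R$ onto $T|\theta(X)$.

In particular, a relation is continuously hyperfinite if and only if it embeds continuously in $E_0$.
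\end{lemma}

\begin{proof}
Let $(K_n)$ be a filtration. By Lemma \ref{quotient}, $K_n$ is a decreasing intersection of clopen equivalence relations. We choose inductively clopen equivalence relations $L_n\supseteq K_n$ such that
\begin{enumerate}
\item $L_n\cap K_{n+1}=K_n$;
\item for $k\le n$, the set $L_k\cap\dots\cap L_n$ lies within distance $1/(n+1)$ of $K_k$.
\end{enumerate}
The first can be arranged because $K_{n+1}\setminus K_n$ is compact. The second can be arranged by compactness, because the first condition for earlier indices gives $L_k\cap\dots\cap L_{n-1}\cap K_n=K_k$.

It follows that $\bigcap_{n\ge k}L_n=K_k$ for all $k$. Thus, with $A_n=X/L_{n-1}$, the natural map $X\to\prod_{n\ge1}A_n$ is continuous and injective, and tail equivalence pulls back to $R$.

Telescope the diagram of $T$ so that there are vertices $v_n$ at level $n$ with at least $2|A_n|$ edges from $v_{n-1}$ to $v_n$. Identifying $A_n$ with a set of these edges embeds the product in the path space. Cylinder sets ending at the same vertex have equal measure, so the image has measure at most $2^{-n}$, for every $n$.
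\end{proof}

Given spaces $Z_1,Z_2,\ldots$, we let $Z^+$ be their disjoint union together with a point $\infty$ to which the $Z_j$ converge.

\begin{lemma}\label{gather}
Let $T$ be a minimal AF-equivalence relation on a Cantor set $X$, let $Z_1,Z_2,\ldots$ be thin, and let $y_0$ be in $X$. There is a homeomorphism $f$ of $Z^+$ onto a thin set such that $f(\infty)=y_0$ and $(z,f(z))\in T$ for all $z$ in each $Z_j$.
\end{lemma}

\begin{proof}
Choose disjoint, non-empty clopen sets $B_j$ which avoid $y_0$ and converge to it. By (F1) and (F2), there are a clopen set $U\supseteq Z_j$ and arbitrarily large $n$ such that each $T_n$-class has fewer points in $U$ than in $B_j$. An injection on finite paths then gives a continuous injection $U\to B_j$ with graph in $T_n$. Let $f$ be its restriction to $Z_j$. The image of $f$ is closed and is a countable union of null sets.
\end{proof}

\section{Absorption}

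We begin by splitting the classes which meet a thin set. When $T|Y$ is \'etale, this is a case of \cite[Theorem 2.1]{Mat1}.

\begin{lemma}\label{split}
Let $T$ be a minimal AF-equivalence relation on a Cantor set $X$ and let $Y$ be thin. There are compact open subrelations $\Delta=S_0\subseteq S_1\subseteq\cdots$ of $T$ whose union $S$ satisfies
\begin{enumerate}
\item each $S$-class meets $Y$ at most once;
\item $S[Y]=T[Y]$;
\item $S$ and $T$ have the same classes outside $T[Y]$;
\item $S$ is minimal and $M(S)=M(T)$.
\end{enumerate}
In particular, $T=S\vee(T|Y)$.
\end{lemma}

\begin{proof}
We may assume $Y\ne\emptyset$. We construct integers $0=m_0<m_1<\cdots$, clopen sets $X=Y_0\supseteq Y_1\supseteq\cdots$ with intersection $Y$, and retractions $\rho_n:X\to Y_n$. The map $\rho_n$ will change only the first $m_n$ edges of a path, in a way depending only on those edges. Call a $T_{m_k}$-class a \emph{$k$-cell}. We require the following.
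\begin{enumerate}
\item[(a)] Every $n$-cell meets $Y_n$.
\item[(b)] Let $c$ be a $k$-cell with $k\le n$. If $c$ meets $Y_n$, then $\rho_n(c)\subseteq c$. Otherwise, $\rho_n$ is constant on $c$.
\item[(c)] For $n\ge1$, each fibre of $\rho_n$ is a union of fibres of $\rho_{n-1}$ and contains an $(n-1)$-cell.
\end{enumerate}

Let $\rho_0$ be the identity. Suppose stage $n$ is complete, and let $N$ bound the sizes of the $n$-cells. By (F1), choose a clopen set $Y_{n+1}$ between $Y$ and $Y_n$, within $1/(n+1)$ of $Y$, whose measure is always less than $1/(2N)$. By (F2), choose $m_{n+1}$ so that $Y_{n+1}$ is a union of cylinders of length $m_{n+1}$ and
\[
0<|c\cap Y_{n+1}|<|c|/(2N)
\]
for every $(n+1)$-cell $c$. Call a cell \emph{vacant} if it misses $Y_{n+1}$. As $c$ contains at least $|c|/N$ $n$-cells, more than $|c\cap Y_{n+1}|$ of them are vacant.

Define $\sigma:X\to Y_{n+1}$ as follows. It is the identity on $Y_{n+1}$. Any other point lies in a vacant $k$-cell $e$ with $k\le n$ maximal. We let $\sigma$ send all of $e$ to one point of $Y_{n+1}$ in the $(k+1)$-cell containing $e$. By the count above, we may arrange that every point of $Y_{n+1}$ is the image of a vacant $n$-cell. All choices can be made in terms of the first $m_{n+1}$ edges. Put $\rho_{n+1}=\sigma\circ\rho_n$.

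Since $\rho_n$ maps each $n$-cell into itself, (c) holds, as does (b) for $k=n+1$. Let $c$ be a $k$-cell with $k\le n$. If $c$ meets $Y_{n+1}$, then both $\rho_n$ and $\sigma$ map $c$ into itself. If not, $\sigma$ is constant on $c$, while $\rho_n$ either maps $c$ into itself or is constant on it. This proves (b).

Let $S_n=\{(x,x')\mid\rho_n(x)=\rho_n(x')\}$. Part 1 holds because each $\rho_n$ fixes $Y$. For a fixed cell $c$, we have $c\cap Y_n=c\cap Y$ for large $n$. By (b), for such $n$, either $\rho_n(c)\subseteq Y$ or $\rho_n$ is constant on $c$, according to whether $c$ meets $Y$ or not. This gives parts 2 and 3.

By (c), each $S$-class contains an $n$-cell for every $n$, and so is dense. By (F3), an $S$-invariant measure vanishes on $S[Y]$. It is therefore $T$-invariant, by parts 2 and 3.
\end{proof}

\begin{thm}\label{absorb}
Let $T$ be a minimal AF-equivalence relation on a Cantor set $X$ and let $Y$ be thin. Let $Q$ be any continuously hyperfinite relation on $Y$ containing $T|Y$. Then $T\vee Q$ is orbit equivalent to $T$.
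\end{thm}

\begin{proof}
By Lemma \ref{copy}, there is a homeomorphism $\theta$ of $Y$ onto a thin set $Y'\subseteq X$ carrying $Q$ onto $T|Y'$. Let $S$ and $S'$ be given by Lemma \ref{split} for $Y$ and $Y'$. Then
\[
T\vee Q=S\vee Q,\qquad T=S'\vee(T|Y').
\]
Since $M(S)=M(T)=M(S')$, Theorem \ref{GPS} gives a homeomorphism $h$ carrying $S$ onto $S'$. The closed sets $h(Y)$ and $Y'$ each meet every $S'$-class at most once. By Theorem \ref{unknot}, $\theta\circ h^{-1}:h(Y)\to Y'$ extends to a homeomorphism $k$ preserving $S'$. Then $k\circ h$ carries $S$ onto $S'$ and $Q$ onto $T|Y'$.
\end{proof}

The same splitting lets us extend filtrations, with no assumption of minimality.

\begin{lemma}\label{extend}
Let $P$ be continuously hyperfinite on a space $X$. Let $Y$ be closed, let $Q\supseteq P|Y$ be a relation on $Y$ with filtration $(Q_n)$, and let $n_0\ge0$. Then $P\vee Q$ has a filtration $(K_n)$ with $K_n|Y=Q_n$ for all $n$, and $K_n=Q_n\cup\Delta$ for $n\le n_0$.
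\end{lemma}

\begin{proof}
By Lemma \ref{copy}, we may assume that $X$ is a thin set for $T=E_0$ and $P=T|X$. Let $S_n$ be given by Lemma \ref{split} for $Y$, and redefine $S_n=\Delta$ for $n\le n_0$. Put $K_n=(S_n|X)\vee Q_n$. By parts 2 and 3 of that lemma, the union of the $K_n$ is $P\vee Q$.

By part 1, $K_n$ is the disjoint union of $S_n|X$ and the set $L_n$ of pairs $(x,x')$ in $X\times X$ for which there is $(y,y')\in Q_n\setminus\Delta$ with $(x,y),(x',y')\in S_n$. Both sets are compact, and the stated equalities follow. On $L_{n+1}$, the pair $(y,y')$ is unique, and so depends continuously on $(x,x')$. Hence $L_n$ is open in $L_{n+1}$, and $K_n$ is open in $K_{n+1}$.
\end{proof}

Suppose that $R$ is a relation on a space and $Z_1,Z_2,\ldots$ are closed subsets. We let $R^+$ be the relation on $Z^+$ which is the pull-back of $R$ on the disjoint union of the $Z_j$, with $\{\infty\}$ as one further class.

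\begin{lemma}\label{glue}
Let $P\subseteq R$ be equivalence relations on a space $W$, and let $Z_1,Z_2,\ldots$ be closed subsets. Suppose that every point outside $\bigcup Z_j$ has the same class in $P$ and $R$. If $P$ and $R^+$ are continuously hyperfinite, then so is $R$.
\end{lemma}

\begin{proof}
Assume again that $W$ is thin for $T=E_0$ and $P=T|W$. Put $\hat R=T\vee R$, so that $\hat R|W=R$. As $T[W]$ is null, we may choose $y_0$ outside it. Let $f$ be as in Lemma \ref{gather} and put $Y=f(Z^+)$. Then $f$ carries $R^+$ onto $\hat R|Y$.

Both entries of a pair in $R\setminus P$ lie in $\bigcup Z_j\subseteq T[Y]$. Hence $\hat R=T\vee(\hat R|Y)$. By Lemma \ref{extend}, $\hat R$ is continuously hyperfinite, and so is its restriction to $W$.
\end{proof}

For orbit relations, the hypothesis on $R^+$ can be checked on each $Z_j$ separately.

\begin{thm}\label{sum}
Let $R$ be the orbit relation of a countable group $\Gamma$ acting on a space. Let $W$ be closed, let $Z_1,Z_2,\ldots$ be closed subsets of $W$, and let $P\subseteq R|W$ be an equivalence relation on $W$. Suppose that
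\begin{enumerate}
\item $P$ and all $R|Z_j$ are continuously hyperfinite;
\item every point of $W\setminus\bigcup Z_j$ has the same class in $P$ and $R|W$.
\end{enumerate}
Then $R|W$ is continuously hyperfinite.
\end{thm}

\begin{proof}
By Lemma \ref{glue}, it suffices to find a filtration of $R^+$. Let $W_k=Z_1\sqcup\dots\sqcup Z_k$ and $R_k=R^+|W_k$.

We first show by induction that $R_k$ is continuously hyperfinite. Suppose $R_k$ has a filtration $(K_n)$. We apply Lemma \ref{glue} on $W_{k+1}$ to the inclusion
\[
R_k\sqcup(R|Z_{k+1})\subseteq R_{k+1}.
\]
For the closed subsets, take $W_k$ and the subsets $Z_{k+1}\cap gZ_i$ of $Z_{k+1}$, for $g$ in $\Gamma$ and $i\le k$. Enumerate them as $V_1,V_2,\ldots$. Each has a continuous injection into $W_k$, given by the identity or by $g^{-1}$, and the relation on their disjoint union is the pull-back of $R_k$. We obtain a filtration on $V^+$ by taking, as the $n$th term, the pull-back of $K_n$ on $V_1\sqcup\dots\sqcup V_n$ and the diagonal elsewhere. So Lemma \ref{glue} applies.

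Next, Lemma \ref{extend} lets us choose filtrations $(K^k_n)_n$ of the $R_k$ successively so that $K^{k+1}_n|W_k=K^k_n$ for all $n$, and $K^{k+1}_n=K^k_n\cup\Delta$ for $n\le k$. Then $\Delta$, followed by the relations $K^n_n\cup\Delta$ for $n\ge1$, is a filtration of $R^+$.
\end{proof}

\section{Group actions}

Let $\mathcal S$ be the class of countable, virtually solvable groups of finite Pr\"ufer rank. It is closed under subgroups and quotients. We use the following results on free actions.

\begin{thm}[{\cite[Theorems 1.3 and 1.4, Lemma 2.1]{CJMST}}]\label{CJ}
Let $\Lambda$ in $\mathcal S$ act freely on a space $\Omega$.
\begin{enumerate}
\item There is $d$ such that, for every finite $F\subseteq\Lambda$, there are a finite $E\subseteq\Lambda$ and a continuous $\chi:\Omega\to\{0,\ldots,d\}$ with this property: if $g_1,\ldots,g_j\in F$ and $\chi$ is constant on $\omega,g_1\omega,\ldots,g_j\cdots g_1\omega$, then $g_j\cdots g_1\in E$.
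\item For every finite $F\subseteq\Lambda$ and $\delta>0$, there are finite sets $F_1,\ldots,F_m\subseteq\Lambda$ and clopen sets $C_1,\ldots,C_m$ such that the sets $fC_i$, $f\in F_i$, partition $\Omega$, and $Ff\subseteq F_i$ for more than $(1-\delta)|F_i|$ elements $f$ of $F_i$.
\end{enumerate}
\end{thm}

We transfer these to an arbitrary action, away from finitely many fixed point sets. If $\Lambda$ acts on $X$ and $D\subseteq\Lambda\setminus\{1\}$ is finite, we let $X_D$ be the open set of points moved by every element of $D$.

\begin{lemma}\label{transfer}
Every countable group $\Lambda$ has a free action on a space $\Omega$ with the following property. Given an action of $\Lambda$ on a space $X$ and a continuous map $\phi$ from $\Omega$ to a finite set $A$, there are a finite $D\subseteq\Lambda\setminus\{1\}$ and a continuous $\psi:X_D\to A$ such that, for each $x$ in $X$, some $\omega$ in $\Omega$ satisfies
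\[
\psi(gx)=\phi(g\omega)\quad\text{whenever }gx\in X_D.
\]
\end{lemma}

\begin{proof}
Let $D_k$ be finite symmetric sets increasing to $\Lambda\setminus\{1\}$. Let $\Omega_k$ be the set of $\omega:\Lambda\to\{0,\ldots,|D_k|\}$ with $\omega(gh)\ne\omega(h)$ for all $g\in D_k$ and $h\in\Lambda$. The group acts by $(g\omega)(h)=\omega(hg)$, and the action on $\Omega=\prod\Omega_k$ is free. A partial function satisfying the defining condition extends, one value at a time, to an element of $\Omega_k$.

Partition $X_{D_k}$ into a sequence of compact open sets $U$ with $gU\cap U=\emptyset$ for $g\in D_k$. Colour these in turn, giving each $x$ the least colour not yet used on $D_kx$. This defines a continuous $c_k:X_{D_k}\to\{0,\ldots,|D_k|\}$ with $c_k(gx)\ne c_k(x)$ whenever $g\in D_k$ and both sides are defined.

The value $\phi(\omega)$ depends only on the $\omega_k(h)$ with $k\le l$ and $h\in B$, for some $l$ and finite $B$. Put $D=\bigcup_{h\in B}h^{-1}D_lh$. For $x$ in $X$, extend the partial functions $h\mapsto c_k(hx)$ to a point $\omega^x$ of $\Omega$. If $x\in X_D$, then $\psi(x)=\phi(\omega^x)$ does not depend on the extension and is continuous in $x$. If $gx\in X_D$, then $g\omega^x$ and $\omega^{gx}$ agree in the relevant coordinates.
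\end{proof}

Applying this to the map $\chi$ of Theorem \ref{CJ} gives the following.

\begin{lemma}\label{cover}
Let $\Lambda$ in $\mathcal S$ act on a space $X$. There is $d$ such that, for every finite $F\subseteq\Lambda$, there are finite sets $E\subseteq\Lambda$, $D\subseteq\Lambda\setminus\{1\}$ and a continuous $\chi:X_D\to\{0,\ldots,d\}$ with this property: if $g_1,\ldots,g_j\in F$ and the points $x,g_1x,\ldots,g_j\cdots g_1x$ lie in $X_D$ and have the same colour, then $g_j\cdots g_1\in E$.
\end{lemma}

\begin{prop}\label{free}
Let $\Lambda$ in $\mathcal S$ act on a space $X$. The orbit relation has a continuously hyperfinite subrelation in which the class of every point with trivial stabilizer is its whole orbit.
\end{prop}

\begin{proof}
Give $\Lambda$ a proper, right-invariant metric. Let $|g|$ be the distance from $g$ to $1$, and let $N_r$ denote the closed $r$-neighbourhood.

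For each $x$ in $X$, we define finite subsets of $\Lambda$, called \emph{pieces}, each having a level $k\ge1$ and a colour $i$ in $\{0,\ldots,d\}$. Consider the sets $N_j(P)$, where $P$ is a piece of colour $i$ and level $j\le k$. By a \emph{$k$-cluster} of colour $i$, we mean the union of a maximal family of these which is connected under intersection. We will find numbers $t_k$, independent of $x$, bounding the diameters of the $k$-clusters. There are no $0$-clusters, and $t_0=0$.

Suppose the levels below $k$ are done, and write $t=t_{k-1}$. Apply Lemma \ref{cover} to the ball of radius $r=4k+3t$, obtaining $\chi_k$ and $D_k$. A \emph{core} of colour $i$ is a maximal subset of
\[
\{g\mid gx\in X_{D_k},\ \chi_k(gx)=i\}
\]
which is connected by steps of length at most $r$. The diameters of the cores have a bound $e_k$, independent of $x$. For each core $C$, we form a piece $P$ of level $k$: it is the union of $N_k(C)$ and all the $(k-1)$-clusters of colour $i$ which meet $N_k(C)$.

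We have $N_k(P)\subseteq N_{2k+t}(C)$. So the sets $N_k(P)$ coming from different cores of one colour are more than $t$ apart, and no $(k-1)$-cluster meets two of them. We may therefore take $t_k=e_k+4k+4t$.

The pieces of $gx$ are those of $x$, multiplied on the right by $g^{-1}$. They have two further properties.
\begin{enumerate}
\item[(a)] For each $g$, only finitely many pieces contain exactly one of $1$ and $g$.
\item[(b)] If $x$ has trivial stabilizer, then for every $k$ some piece of level $k$ contains $N_k(1)$.
\end{enumerate}
Property (b) holds because $1$ lies in a core at each level. For (a), note that pieces of the same level and colour are disjoint. Suppose $P$ has level $k\ge|g|$ and contains one of $1,g$. Then $N_k(P)$ contains both. By construction, a piece of the same colour and higher level either contains $N_k(P)$ or misses it. This proves (a).

The pieces of level $k$ containing $1$ are determined by $\chi_1,\ldots,\chi_k$ at the points $gx$, for $g$ in a fixed finite set. So there is a finite $D_k'\subseteq\Lambda\setminus\{1\}$ such that these pieces are locally constant on $X_{D_k'}$. We enlarge $D'_k$ to contain all $g\ne1$ with $|g|\le t_k$. Choose compact open sets $W_{k,1}\subseteq W_{k,2}\subseteq\cdots$ with union $X_{D_k'}$.

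Fix $n$. Call a piece $P$ of level $k$ \emph{active} if $k\le n$ and $Px\subseteq W_{k,n}$. Call it \emph{maximal} if, in addition, it lies in no active piece of higher level. The collection of active pieces containing a given element is a locally constant function on all of $X$. Let $O_n\subseteq\Lambda\times X$ consist of the units, together with all $(g,x)$ such that $1$ and $g$ lie in exactly the same maximal pieces of $x$, and in at least one.

This is a compact open subgroupoid of $\Lambda\times X$. It is principal: if $(g,x)\in O_n$ and $g\ne1$, then $x\in W_{k,n}$ and $|g|\le t_k$ for some $k$, so $gx\ne x$. Put $K_n=\bigcap_{m\ge n}O_m$. Then $K_n=K_{n+1}\cap O_n$ is open in $K_{n+1}$, and $(g,x)\mapsto(x,gx)$ embeds each $K_n$ in $X\times X$. The images, preceded by $\Delta$, are a filtration of a subrelation of the orbit relation.

Finally, let $x$ have trivial stabilizer and let $g$ be in $\Lambda$. Every piece of $x$ is active for large $n$. By (b), each of the finitely many pieces in (a) fails to be maximal for large $n$. Also, for large $n$, $1$ lies in an active piece and hence in a maximal one. Thus $(g,x)\in O_n$ for all large $n$.
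\end{proof}

From now on, $\Gamma$ is in $\mathcal S$ and acts on a space $X$ with virtually polycyclic stabilizers and orbit relation $R$. Let $\mathcal H$ be the set of subgroups $H$ whose fixed point set $\Fix(H)$ is non-empty.

\begin{lemma}\label{noether}
The set $\mathcal H$ is countable and has no infinite, strictly increasing chain. If $H\in\mathcal H$ and $H\subseteq gHg^{-1}$, then $g\in N(H)$.
\end{lemma}

\begin{proof}
Subgroups of virtually polycyclic groups are finitely generated, so $\mathcal H$ is countable. By compactness, the union of an increasing chain in $\mathcal H$ has a fixed point. It is then finitely generated, so the chain is eventually constant. For the last statement, apply this to the chain $g^nHg^{-n}$, $n\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
We show that $R|\Fix(H)$ is continuously hyperfinite for every $H$ in $\mathcal H$. The case $H=\{1\}$ is the theorem. By Lemma \ref{noether}, we may assume the claim for all members of $\mathcal H$ strictly containing $H$. Let $Z_1,Z_2,\ldots$ list their fixed point sets, padded with empty sets if necessary.

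The group $\Lambda=N(H)/H$ is in $\mathcal S$ and acts on $W=\Fix(H)$. Let $P$ be the relation on $W$ given by Proposition \ref{free}. A point $x$ of $W\setminus\bigcup Z_j$ has stabilizer exactly $H$, so its $P$-class is $\Lambda x$. If $gx\in W$, then $H\subseteq gHg^{-1}$, and so $g\in N(H)$. Thus the class of $x$ in $R|W$ is also $\Lambda x$, and Theorem \ref{sum} applies.
\end{proof}

\section{Affability}

Let a countable group $\Gamma$ act on a Cantor set $X$. A subgroupoid $\Pi$ of $\Gamma\times X$ is \emph{elementary} if it is compact, open, principal and contains the units. It is \emph{$(F,\epsilon)$-invariant} if, in each of its classes, the proportion of points $x$ with $F\times\{x\}\not\subseteq\Pi$ is less than $\epsilon$. The action is \emph{almost finite} \cite{Mat2} if such a $\Pi$ exists for every finite $F\subseteq\Gamma$ and $\epsilon>0$.

The next proof uses a large AF subrelation, an idea which goes back to \cite{For} in the case of $\Z^d$.

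\begin{proof}[Proof of Theorem \ref{criterion}]
An affable relation is continuously hyperfinite. Conversely, suppose that the orbit relation $R$ is continuously hyperfinite.

We claim that every elementary $\Pi'$ lies in an $(F,\epsilon)$-invariant elementary subgroupoid. Choose a continuous $c:X\to\Gamma$ such that $(c(x),x)\in\Pi'$ and $\rho(x)=c(x)x$ is constant on $\Pi'$-classes. Let $C$ be the range of $c$ and put $F'=C\cup C^{-1}\cup CF$. Take an $(F',\delta)$-invariant $\Pi$ and define
\[
\Pi''=\{(g,x)\mid (c(gx)\,g\,c(x)^{-1},\rho(x))\in\Pi\}.
\]
This is elementary and contains $\Pi'$. Its classes are the non-empty sets $\rho^{-1}(J)$, where $J$ is a $\Pi$-class.

Let $J^\circ$ be the set of $x$ in $J$ with $F'\times\{x\}\subseteq\Pi$. Each such $x$ lies in $\rho^{-1}(J)$ and satisfies $F\times\{x\}\subseteq\Pi''$. Every other point of $\rho^{-1}(J)$ lies in $J\setminus J^\circ$ or in $C^{-1}(J\setminus J^\circ)$. The proportion of these is at most $(1+|C|)\delta/(1-\delta)$. Taking $\delta$ small proves the claim.

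We thus obtain elementary $\Pi_1\subseteq\Pi_2\subseteq\cdots$, with $\Pi_n$ being $(F_n,1/n)$-invariant, where $F_n$ increases to $\Gamma$. Their union defines an AF-equivalence relation $T\subseteq R$. For $\mu$ in $M(T)$ and $g$ in $F_n$, the clopen set $\{x\mid(g,x)\notin\Pi_n\}$ has measure less than $1/n$. It follows that $\mu$ is $\Gamma$-invariant, and that
\[
Z_g=\{x\mid(g,x)\notin\Pi_n\text{ for all }n\}
\]
is $T$-thin. Every non-empty, closed $T$-invariant set carries a measure in $M(T)$, and such a measure has full support. So $T$ is minimal.

By Lemma \ref{gather}, there is a thin set $Y$ with $Z_g\subseteq T[Y]$ for all $g$. Both entries of a pair in $R\setminus T$ lie in $\bigcup Z_g$, so $R=T\vee(R|Y)$. By Theorem \ref{absorb}, $R$ is orbit equivalent to $T$.
\end{proof}

For the rest of the section, we consider an action as in Theorem \ref{main}. It remains to establish almost finiteness, after a reduction. The passage from finite dimension to comparison, and from there to almost finiteness, follows \cite{Kerr}; see \cite{GGGKN} for essentially free actions. Here it is combined with the induction on stabilizers.

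For $A$ closed and $B$ clopen, write $A\prec B$ if there is a continuous $c:A\to\Gamma$ such that $x\mapsto c(x)x$ is an injection of $A$ into $B$. By compactness, the same is then true of a clopen neighbourhood of $A$. Consequently, if $A_1\prec B_1$ and $A_2\prec B_2$, with $B_1$ and $B_2$ disjoint, then $A_1\cup A_2\prec B_1\cup B_2$.

\begin{lemma}\label{compare}
If $A$ is thin and $B$ is non-empty and clopen, then $A\prec B$.
\end{lemma}

\begin{proof}
We prove this for $A\subseteq W=\Fix(H)$, where $H\in\mathcal H$, assuming it for all larger members of $\mathcal H$. Let $d$ be as in Lemma \ref{cover} for the action of $\Lambda=N(H)/H$ on $W$. Choose disjoint, non-empty clopen sets $B_0,\ldots,B_d,B_*$ in $B$.

By (F1) and (F2), there is a finite, non-empty $F\subseteq\Gamma$ with
\[
\#\{g\in F\mid gx\in A\}\le\#\{g\in F\mid gx\in B_i\}
\]
for all $x$ in $X$ and all $i$. Put $C=FF^{-1}$. For finite $J\subseteq A$, summing over $x$ in $F^{-1}J$ and dividing by $|F|$ gives
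\begin{equation}\label{hall}
|J|\le|CJ\cap B_i|.
\end{equation}

Apply Lemma \ref{cover} to the image of $C^2\cap N(H)$ in $\Lambda$, obtaining $E$, $D$ and $\chi$. Enlarge $D$ to contain $E\setminus\{1\}$. Let $\Sigma$ be the union of $W\setminus W_D$ and the sets $W\cap g^{-1}W$, for $g$ in $C^2\setminus N(H)$. By Lemma \ref{noether}, $\Sigma$ is a finite union of sets $\Fix(H')$ with $H'\supsetneq H$. Subdividing $B_*$ and using the inductive hypothesis, we find a clopen $U\supseteq A\cap\Sigma$ with $U\prec B_*$. It remains to show that $A_i\prec B_i$, where
\[
A_i=\{x\in A\setminus U\mid\chi(x)=i\}.
\]

Let $K$ be the equivalence relation on $A_i$ generated by the pairs $(x,y)$ with $Cx\cap Cy\ne\emptyset$. Since $A_i$ misses $\Sigma$, such a pair has $y=gx$ with $g\in C^2\cap N(H)$. Hence every pair in $K$ has the form $(x,\lambda x)$ with $\lambda\in E$. The classes thus have at most $|E|$ points, so $K$ is closed. As $A_i$ is a compact subset of $W_D$, the set $K\setminus\Delta$ is closed as well.

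Let $\{x_1,\ldots,x_s\}$ be a $K$-class. By (\ref{hall}) and Hall's marriage theorem, there are $g_l$ in $C$ such that the $g_lx_l$ are distinct points of $B_i$. Choose disjoint clopen neighbourhoods $V_l$ of the $x_l$ such that the $g_lV_l$ are disjoint subsets of $B_i$. By Lemma \ref{quotient}, the class has a $K$-saturated, relatively clopen neighbourhood in $A_i$ which lies in $\bigcup V_l$. On this neighbourhood, put $c(x)=g_l$ for $x$ in $V_l$.

Finitely many of these neighbourhoods cover $A_i$, and we may make them disjoint by taking differences. The resulting map $x\mapsto c(x)x$ is injective on each $K$-class. Different classes have disjoint images, by the definition of $K$.
\end{proof}

\begin{lemma}\label{af}
If $\Fix(g)$ is thin for every $g\ne1$, then the action is almost finite.
\end{lemma}

\begin{proof}
Let $F$ and $\epsilon$ be given. Apply part 2 of Theorem \ref{CJ}, with $\delta\le\epsilon/2$, to the space $\Omega$ of Lemma \ref{transfer}. As $\Gamma$ is infinite, we may enlarge $F$ to ensure $|F_i|>2/\epsilon$. Translating, we may also assume that $1\in F_i$. Put $\phi(\omega)=(i,f)$ for $\omega$ in $fC_i$, and let $D$ and $\psi$ be given by Lemma \ref{transfer}. Define open sets
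\[
B_i=\{x\mid F_ix\subseteq X_D,\ \psi(x)=(i,1)\}.
\]
Then $\psi=(i,f)$ on $fB_i$, for $f$ in $F_i$, so these sets are pairwise disjoint. They cover every point $y$ with $F_iF_i^{-1}y\subseteq X_D$ for all $i$. The points which fail this condition form a finite union $\Sigma$ of fixed point sets, which is thin.

Choose a non-empty clopen set $B$ contained in some $B_i$. By Lemma \ref{compare}, $\Sigma$ has a clopen neighbourhood $U$ with $U\prec B$, by means of a map $c$. By compactness, there are clopen sets $B_i'\subseteq B_i$ whose union contains $B$ and such that the sets $F_iB_i'$ cover $X\setminus U$.

Let $\Pi$ be generated by the units, the elements $(f,x)$ with $f\in F_i$ and $x\in B_i'$, and the elements $(c(y),y)$ with $y$ outside $\bigcup F_iB_i'$. It is elementary, and each class is a set $F_ix$ with at most one point added. So it is $(F,\epsilon)$-invariant.
\end{proof}

The reduction to thin fixed point sets is a familiar argument for groups with countably many subgroups; compare \cite{Jos}.

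\begin{proof}[Proof of Theorem \ref{main}]
Call a subgroup \emph{typical} if the points having it as their stabilizer form a set of positive measure for some $\mu$ in $M(R)$. As $\mathcal H$ is countable, almost every point has a typical stabilizer, for each $\mu$. As $\Gamma$ is amenable, $M(R)$ is not empty.

Let $H$ be typical. Its conjugates correspond to disjoint sets of equal positive measure, so there are finitely many of them. The union of their fixed point sets is closed and invariant, and so equals $X$. Hence every stabilizer contains a conjugate of $H$. By Lemma \ref{noether}, all typical subgroups are conjugate.

The points fixed by two different conjugates of $H$ form a closed invariant set. It is null, again by Lemma \ref{noether}, and so is empty. Thus the finitely many translates of $W=\Fix(H)$ form a clopen partition of $X$.

It follows that $R|W$ is the orbit relation of the minimal action of $\Lambda=N(H)/H$ on $W$. Moreover, $R$ is orbit equivalent to the product of $R|W$ with the full relation on a finite set. It therefore suffices to show that $R|W$ is affable.

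The action of $\Lambda$ satisfies the hypotheses of the theorem. Each of its invariant measures extends to a finite $\Gamma$-invariant measure on $X$, so the fixed point set of each $\lambda\ne1$ is thin. By Lemma \ref{af}, the action is almost finite. By Theorems \ref{embed} and \ref{criterion}, it is affable. Theorem \ref{GPS} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Kcor}]
By \cite[Theorem 1.1]{Put}, there is a minimal \'etale equivalence relation $R'$ on a Cantor set such that $C^*(R')$ is tracially AF with $K$-theory $(G_0,G_1)$. By its construction, $R'=T\vee Q$. Here $T$ is a minimal AF-equivalence relation with dimension group $G_0$. The relation $Q$ is defined on a thin set $Y$, made of two copies of the path space of another Bratteli diagram. It is generated by tail equivalence and the identification of the two copies, so it contains $T|Y$ and is continuously hyperfinite.

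By Theorem \ref{absorb}, $R'$ is orbit equivalent to $T$. The group $D_m(T)$ is the quotient of $G_0$ by its infinitesimals. So $T$ is orbit equivalent to $R$, by Theorems \ref{main} and \ref{GPS}. We transport the topology of $R'$ to $R$.
\end{proof}

\end{document}
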